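\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\Asf{{\mathsf A}}
\def\Dcal{{\mathcal D}}
\def\Kbar{{\bar K}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\an{\mathrm{an}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Small Points on Drinfeld Modules of Special Characteristic]{The Bogomolov Conjecture for Drinfeld Modules of Special Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Bogomolov and Manin-Mumford statements for arbitrary products of non-isotrivial Drinfeld modules of special characteristic. A subvariety has dense small points exactly when it is a torsion translate of an algebraic subgroup preserved by a product of endomorphisms of degree greater than one. No assumption is made on the ranks or the endomorphism rings, and the points may be inseparable. Along the way we show that the additive correspondences preserving the torsion of such a module form a division algebra of finite dimension over a global field.
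\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$ be the function field of a curve over $k$. Write $\Kbar\{\tau\}$ for the ring of additive polynomials over $\Kbar$ under composition, where $\tau(x)=x^p$. Let $A$ be the ring of elements of a global function field which are regular away from one place. A Drinfeld module is a ring homomorphism $\varphi:A\to\Kbar\{\tau\}$, $a\mapsto\varphi_a$, whose image is not contained in $\Kbar$. It has \emph{generic characteristic} if $a\mapsto\varphi_a'(0)$ is injective, and \emph{special characteristic} otherwise. It is \emph{isotrivial} if it is isomorphic over $\Kbar$ to a module defined over $k$. We denote its canonical height by $h_\varphi$, and its centralizer in $\Kbar\{\tau\}$ by $\End(\varphi)$.

Denis \cite{Denis} conjectured a Manin-Mumford theorem for Drinfeld modules of generic characteristic, and Scanlon \cite{Scanlon} proved it: a subvariety with dense torsion is a torsion translate of a submodule. In special characteristic this conclusion is false, even for non-isotrivial modules. The purpose of this paper is to find and prove the correct statement, together with its extension to points of small height.

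Let $\varphi_1,\dots,\varphi_n$ be Drinfeld modules, possibly for different rings $A$. A point of $\GG_a^n$ is \emph{torsion} if its $i$-th coordinate is torsion for $\varphi_i$ for every $i$. We call a subvariety \emph{special} if it has the form $\xi+H$, where $\xi$ is torsion and $H$ is a connected algebraic subgroup satisfying
\begin{equation*}
(\psi_1\times\dots\times\psi_n)(H)=H
\end{equation*}
for some $\psi_i\in\End(\varphi_i)$ with $\deg\psi_1=\dots=\deg\psi_n>1$. Subvarieties and subgroups are always reduced, and $\deg$ is the degree in $x$. Put
\begin{equation*}
h(x_1,\dots,x_n)=\sum_i h_{\varphi_i}(x_i),\qquad X(\epsilon)=\{P\in X(\Kbar)\mid h(P)<\epsilon\}.
\end{equation*}

\begin{thm}\label{MainThm}
Let $\varphi_1,\dots,\varphi_n$ be non-isotrivial Drinfeld modules of special characteristic over $\Kbar$. For an irreducible closed subvariety $X$ of $\GG_a^n$ over $\Kbar$, these statements are equivalent:
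\begin{quote}
{\bf (a)} $X(\epsilon)$ is Zariski dense in $X$ for every $\epsilon>0$; \\
{\bf (b)} the torsion points of $X$ are Zariski dense in $X$; \\
{\bf (c)} $X$ is special.
\end{quote}
Consequently every closed subvariety of $\GG_a^n$ contains only finitely many maximal special subvarieties, and $h$ has a positive lower bound on their complement.
\end{thm}

The part of this theorem which concerns torsion holds over any field.

\begin{thm}\label{MMThm}
Let $\varphi_1,\dots,\varphi_n$ be Drinfeld modules of special characteristic over an algebraically closed field $L$, none of which is isomorphic to a module over $\bar\FF_p$. An irreducible closed subvariety of $\GG_{a,L}^n$ has Zariski dense torsion if and only if it is special.
\end{thm}

Taking for $X$ the diagonal of $\GG_a^2$, we find out when two modules have the same canonical height.

\begin{cor}\label{PairCor}
For non-isotrivial Drinfeld modules $\varphi_1,\varphi_2$ of special characteristic over $\Kbar$, these statements are equivalent:
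\begin{quote}
{\bf (a)} $h_{\varphi_1}+h_{\varphi_2}\to0$ along some sequence of distinct points of $\Kbar$; \\
{\bf (b)} $\varphi_1$ and $\varphi_2$ share infinitely many torsion points; \\
{\bf (c)} $h_{\varphi_1}=h_{\varphi_2}$; \\
{\bf (d)} $\End(\varphi_1)\cap\End(\varphi_2)$ has an element of degree greater than one.
\end{quote}
\end{cor}

\subsection{Examples}
In $\S$~\ref{ExampleSection} we show that non-isotriviality cannot be dropped. We also exhibit a non-isotrivial $\FF_p[T]$-module $\varphi$ and a line in $\GG_a^2$ which has infinitely many torsion points but is not preperiodic under $\varphi_T\times\varphi_T$. Thus the maps $\psi_i$ cannot always be taken to be iterates of a given $\varphi_a$.

\subsection{Summary of methods}
We work at a place of bad reduction. In special characteristic the filled Julia set there is a Cantor family of discs, all of the same positive radius. This has two consequences which work against each other. Because the radius is positive, a polynomial with unit coefficients is never small on the support of the canonical measure. Because the family is uncountable, the support contains a Berkovich point with trivial residue field extension. Near such a point, the equation of the translate $Y-Q$ of a hypersurface $Y$ has a reduction independent of $Q\in Y$, and so one fixed polynomial is small at the differences $P-Q$ of nearby points of $Y$. By the equidistribution theorem, this is incompatible with the density of small points unless $Y$ is a coset.

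It remains to decide which subgroups have dense small points. These are described by a skew field of additive correspondences. By counting discs at the bad place we show that it is finite over its center, and the maps $\psi_i$ are found in that center.

\subsection{Related work}
Scanlon's proof \cite{Scanlon} uses the model theory of difference fields. Ghioca \cite{GhiocaEq} studied equidistribution and the Bogomolov problem in generic characteristic. In special characteristic, the closest earlier work known to us is Ghioca's Mordell-Lang theorem \cite{GhiocaML}, which rests on the model theory of separably closed fields. As far as we know, Theorems~\ref{MainThm} and \ref{MMThm} were open even for curves in the square of a single module. Pink \cite{Pink} showed, using Galois representations, that the growth of the endomorphism ring under restriction to subrings of $A$ is governed by a central division algebra over a smaller global field. The algebra of $\S$~\ref{AlgebraSection} reflects the same phenomenon, but we define it without any commutation hypothesis and do not use his results.

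The use of differences of small points is due to Ullmo \cite{Ullmo} and Zhang \cite{Zhang}, and Gubler \cite{GublerBog} carried their argument to a place of degeneration of an abelian variety over a function field. Gubler compares dimensions of tropical varieties, whereas our Julia sets are totally disconnected. The geometric Bogomolov conjecture for abelian varieties was completed by Xie-Yuan \cite{XieYuan}.

In characteristic zero, split polarized maps of $(\PP^1)^n$ were treated by Ghioca-Nguyen-Ye \cite{GNY} and Mavraki-Schmidt-Wilms \cite{MSW}, and Ji-Yap \cite{JiYap} have recently given uniform versions. The need for commuting maps in dynamical Manin-Mumford statements was discovered by Ghioca-Tucker-Zhang \cite{GTZ}. In Proposition~\ref{FiniteProp} we pass from common small points to equal Green functions by the argument of Petsche-Szpiro-Tucker \cite{PST} and Baker-DeMarco \cite{BakerDeMarco}.

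\section{Algebraic Preliminaries}

\subsection{Additive polynomials}\label{AdditiveSect}
The ring $\Kbar\{\tau\}$ is Euclidean on both sides; see \cite{Goss}, Ch.~1. It therefore has a skew field of fractions $\Dcal$, to which $\deg$ extends multiplicatively, and $w=-\log_p\deg$ is a valuation on $\Dcal$. Any finitely many elements of $\Dcal$ can be written as $\beta_j\alpha^{-1}$ with a common denominator $\alpha$.

A connected one-dimensional subgroup of $\GG_a^n$ is the image of a map $(\beta_1,\dots,\beta_n):\GG_a\to\GG_a^n$ with $\beta_j\in\Kbar\{\tau\}$. Nonzero additive polynomials are surjective on $\Kbar$. Hence if $\beta_i\neq0$, the image depends only on the ratios $\beta_j\beta_i^{-1}\in\Dcal$.

\subsection{Reduction to one polynomial}
Let $\varphi$ be a non-isotrivial Drinfeld module of special characteristic, and let $f=\varphi_a$ for a nonconstant $a\in A$. Then $\deg f>1$ and $f'(0)\in\bar\FF_p$. The torsion points of $\varphi$ are the preperiodic points of $f$; they form an infinite group $T_f$. The height $h_\varphi$ is the canonical height $h_f$ of $f$. We recall that commuting polynomials of degree greater than one have the same preperiodic points and the same canonical height.

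After a change of coordinate we may assume that $f$ is monic. Then $f\notin k\{\tau\}$. Otherwise $T_f$ would be an infinite subset of $k$ preserved by every $\varphi_b$, and $\varphi$ would be defined over $k$. From now on the symbols $f$ and $f_i$ denote monic polynomials obtained in this way.

\begin{lem}\label{DenomLem}
If $\delta\in\Dcal$ commutes with $f$, then $g(f)\delta\in\Kbar\{\tau\}$ for some nonzero $g\in\FF_p[X]$.
\end{lem}
\begin{proof}
Let $\alpha\neq0$ generate the left ideal $\{\gamma\in\Kbar\{\tau\}\mid\gamma\delta\in\Kbar\{\tau\}\}$. The ideal contains $\alpha f$, so $f$ preserves the finite group of roots of $\alpha$. Write $\alpha=\tau^j\alpha_0$ with $\alpha_0$ separable. Choose $g\neq0$ such that $g(f)$ kills the roots of $\alpha$, and such that $g$ is divisible by the $j$-th power of the minimal polynomial of $f'(0)$ over $\FF_p$. Then $g(f)=\tau^j\gamma\alpha_0$ for some $\gamma\in\Kbar\{\tau\}$, and this is a left multiple of $\alpha$.
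\end{proof}

\section{Local Considerations}\label{LocalSection}

\subsection{Notation}
In $\S\S$~\ref{LocalSection}--\ref{AlgebraSection} we assume that $k$ is countable; this restriction is removed in $\S$~\ref{ProofSection}. We replace $K$ by a finite extension whenever convenient. Fix a place $v$ of $K/k$ and an extension of it to $\Kbar$, and let $\Omega$ be the completion of $\Kbar$. Thus $\Omega$ is algebraically closed and has a countable dense subset.

Let $\Asf^N$ be the Berkovich affine $N$-space over $\Omega$, and let $\mathcal H(\zeta)$ be the completed residue field of a point $\zeta$; see \cite{Berkovich}. The \emph{Shilov point} of a closed polydisc is the point given by its supremum norm. The Shilov point of the unit polydisc is the \emph{Gauss point}. We write $B(R)$ for the closed disc of radius $R$ about $0$.

\subsection{Level discs}\label{DiscSect}
Let $f=\sum a_i\tau^i$ have degree $q$, and let
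\begin{equation*}
G_{f,v}(x)=\lim_{m\to\infty}q^{-m}\log^+|f^m(x)|.
\end{equation*}
Since $f$ is additive,
\begin{equation}\label{Ultra}
G_{f,v}(x-y)\leq\max\{G_{f,v}(x),G_{f,v}(y)\}.
\end{equation}
Fix a large $R_0\in|\Omega^\times|$ and put $E_m=f^{-m}(B(R_0))$. These groups decrease with $m$, and for some $\epsilon_0>0$ we have
\begin{equation}\label{Levels}
E_m=\{G_{f,v}\leq q^{-m}\epsilon_0\}=\ker(f^m)+B(R_m),
\end{equation}
where $R_{m+1}$ is determined by $\max_i|a_i|R_{m+1}^{p^i}=R_m$. We call the finitely many cosets of $B(R_m)$ in $E_m$ the \emph{discs of level $m$}.

Because $|a_0|\leq1$, the radii $R_m$ decrease strictly to the \emph{positive} limit
\begin{equation*}
r=\min_{i\geq1}|a_i|^{-1/(p^i-1)}.
\end{equation*}
For the rest of $\S$~\ref{LocalSection} we rescale the coordinate over $\Omega$ so that $r=1$. Then $f$ has integral coefficients, and its reduction has some degree $\bar q$ with $1<\bar q\leq q$. We say that $f$ is \emph{good} at $v$ if $\bar q=q$, and \emph{bad} otherwise.

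In the good case there is one disc of each level. In general $f:B(R_{m+1})\to B(R_m)$ has degree $\bar q$ for large $m$. Since $\ker(f^m)$ permutes the discs of level $m$ transitively, each of them then contains exactly $q/\bar q$ discs of level $m+1$. So in the bad case there are uncountably many nested sequences of level discs.

Every $f$ is bad somewhere. Indeed, the original monic polynomial has a nonconstant coefficient $a_i$ with $i\geq1$. At a pole of $a_i$ we have $r<1$, so the leading coefficient after rescaling is not a unit.

\subsection{The canonical measure}\label{MeasureSect}
Given $f_1,\dots,f_N$, a \emph{polydisc of level $m$} is a product of discs of level $m$, one for each $f_i$. The canonical measure $\mu$ on $\Asf^N$ is the product of the canonical measures of the $f_i$. It is the weak limit of the normalized pullbacks, under $f_1^m\times\dots\times f_N^m$, of the Dirac mass at the Shilov point of level $0$. Equivalently, it is the weak limit of the uniform probability measures on the Shilov points of the polydiscs of level $m$.

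In particular, every level polydisc has positive measure. The projection of $\mu$ to the good coordinates is the Dirac mass at the Gauss point.

\begin{lem}\label{LowerLem}
Let $F\in\Omega[z_1,\dots,z_N]$ be a nonzero polynomial whose nonzero coefficients all have absolute value $1$. Then $|F|\geq1$ on the support of $\mu$.
\end{lem}
\begin{proof}
Translating the variables does not change the coefficients of top total degree. Hence $F$ has supremum norm at least $1$ on every polydisc whose radii are at least $1$. The closed set $\{|F|\geq1\}$ therefore contains the Shilov points of all the level polydiscs.
\end{proof}

\begin{lem}\label{PointLem}
Suppose that $f_1,\dots,f_s$ are good at $v$ and that $f_{s+1},\dots,f_N$ are bad. There is a point $\zeta\in\Asf^N$ with the following properties:
\begin{quote}
{\bf (a)} no nonzero polynomial over $\Omega$ vanishes at $\zeta$; \\
{\bf (b)} the residue field of $\mathcal H(\zeta)$ has transcendence degree $s$ over that of $\Omega$; \\
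{\bf (c)} every neighborhood of $\zeta$ has positive measure, and if $s=0$ it contains a level polydisc.
\end{quote}
\end{lem}
\begin{proof}
Let $\zeta_s$ be the Gauss point of $\Asf^s$. Suppose that $\zeta_{j-1}\in\Asf^{j-1}$ has been constructed, where $s<j\leq N$, and let $\Omega'$ be the completed algebraic closure of $\mathcal H(\zeta_{j-1})$. This field has a countable dense subset. Points belonging to different nested sequences of level discs for $f_j$ are at distance greater than $1$. So only countably many of these sequences have a common point in $\Omega'$, and we may choose a sequence which has none.

Its intersection in the Berkovich line over $\Omega'$ is a single point of type $4$. The completed residue field of that point is a transcendental extension of $\Omega'$ with the same residue field. Let $\zeta_j$ be its image in $\Asf^j$. The line over $\Omega'$ surjects onto the fiber above $\zeta_{j-1}$, so $\zeta_j$ is the only point of that fiber whose last coordinate lies in all the chosen discs.

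The point $\zeta=\zeta_N$ satisfies {\bf (a)} and {\bf (b)}. Let $Z_m$ be the set of points above $\zeta_s$ whose bad coordinates lie in the chosen discs of level $m$. The sets $Z_m$ are compact and decreasing, they have positive measure, and their intersection is $\{\zeta\}$. Every neighborhood of $\zeta$ contains one of them, which proves {\bf (c)}.
\end{proof}

\subsection{Hypersurfaces}
Consider $f_0,\dots,f_e$, and an irreducible hypersurface $Y=\{F=0\}$ in $\AA^{e+1}$ whose equation involves $x_0$. Let $\pi:Y\to\AA^e$ be the projection which forgets $x_0$.

\begin{prop}\label{LocalProp}
{\bf (a)} Suppose that $f_0,\dots,f_s$ are good at $v$ and the others are bad. There are an open set $U\subset\Asf^e$ of positive measure and a compact set $Z\subset\Asf^{s+1}$ of measure zero such that $(x_0,\dots,x_s)\in Z$ at every point of $Y$ above $U$.

{\bf (b)} Suppose that $f_0,\dots,f_e$ are all bad at $v$. There are an open set $U\subset\Asf^e$ containing a level polydisc, an integer $l$, and a compact set $Z\subset\Asf^{e+1}$ of measure zero with the following property. If $P,Q\in Y(\Omega)$ lie in the same polydisc of level $l$ and $\pi(Q)\in U$, then $P-Q\in Z$.
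\end{prop}
\begin{proof}
Let $\zeta\in\Asf^e$ be given by Lemma~\ref{PointLem} for $f_1,\dots,f_e$. The leading coefficient of $F$ in $x_0$ does not vanish at $\zeta$, so $\pi$ is finite above a neighborhood of $\zeta$. Thus $\zeta$ has finitely many preimages $\eta_1,\dots,\eta_u\in Y^\an$, and each $\mathcal H(\eta_j)$ is finite over $\mathcal H(\zeta)$. By properness, any neighborhood of $\{\eta_1,\dots,\eta_u\}$ contains $\pi^{-1}(U)$ for some open neighborhood $U$ of $\zeta$.

In case {\bf (a)}, the residue field of $\mathcal H(\eta_j)$ has transcendence degree $s$. So the image of $\eta_j$ in $\Asf^{s+1}$ is not the Gauss point. Take for $Z$ a compact neighborhood of these images which omits the Gauss point.

In case {\bf (b)}, each $\mathcal H(\eta_j)$ has the same residue field as $\Omega$. Expand
\begin{equation*}
F(Q+z)=\sum_\nu c_\nu(Q)z^\nu.
\end{equation*}
The $c_\nu$ are regular functions on $Y$, and at least one of them is a nonzero constant. For each $j$ choose $\nu_j$ maximizing $|c_\nu(\eta_j)|$. We can then find $\theta<1$ and elements $b_{j,\nu}\in\Omega$, each zero or of absolute value $1$, with $b_{j,\nu_j}=1$, such that
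\begin{equation}\label{Constant}
c_{\nu_j}\neq0\quad\text{and}\quad|c_\nu/c_{\nu_j}-b_{j,\nu}|<\theta\quad\text{for all }\nu
\end{equation}
holds at $\eta_j$. These conditions are open. Choose $U$ so that every point above $U$ satisfies $(\ref{Constant})$ for some $j$, and put $F_j=\sum_\nu b_{j,\nu}z^\nu$.

Choose $\rho>1$ with $\theta\rho^{\deg F}<1$, and then $l$ so large that all discs of level $l$ have radius at most $\rho$. Define
\begin{equation*}
Z=\{z\in\Asf^{e+1}\mid\max_i|z_i|\leq\rho,\ \min_j|F_j(z)|\leq\theta\rho^{\deg F}\}.
\end{equation*}
This set is compact, and has measure zero by Lemma~\ref{LowerLem}. If $P$ and $Q$ are as in the statement, then $z=P-Q$ satisfies $\max_i|z_i|\leq\rho$ and $F(Q+z)=0$. Choose $j$ such that $(\ref{Constant})$ holds at $Q$. Then
\begin{equation*}
|F_j(z)|=\bigl|F_j(z)-F(Q+z)/c_{\nu_j}(Q)\bigr|\leq\theta\rho^{\deg F},
\end{equation*}
so $z\in Z$.
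\end{proof}

\section{Global Considerations}

\subsection{Heights and equidistribution}
Proportions of conjugates are measured with the Haar probability measure on $\Aut(\Kbar/K)$. We have
\begin{equation}\label{HeightSum}
h_f(x)=\sum_v\int G_{f,v}(\sigma x)\,d\sigma.
\end{equation}
Benedetto \cite{Benedetto} proved that the points of canonical height zero for a non-isotrivial polynomial over a function field are its preperiodic points. So $h_f$ vanishes precisely on $T_f$.

A sequence of points is \emph{small} if its heights tend to zero. By $(\ref{Levels})$ and $(\ref{HeightSum})$, for fixed $v$ and $m$, the proportion of conjugates of its terms which lie in a polydisc of level $m$ then tends to $1$.

A sequence in an irreducible variety is \emph{generic} if each proper closed subvariety contains only finitely many of its terms. We say that $X$ has \emph{dense small points} if it satisfies {\bf (a)} of Theorem~\ref{MainThm}. As $\Kbar$ is countable, this is equivalent to the existence of a generic small sequence in $X$. The property passes to products and to closures of coordinate projections. By $(\ref{Ultra})$, the difference of two small sequences is small.

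We use the following case of the equidistribution theorem over function fields, due to Faber \cite{Faber} and Gubler \cite{GublerEq}.

\begin{thm}\label{EquiThm}
Let $W$ be an irreducible variety and $\pi:W\to\AA^N$ a finite surjective morphism. Let $\{P_m\}$ be a generic sequence in $W(\Kbar)$ such that $\{\pi(P_m)\}$ is small for $f_1,\dots,f_N$. Then at each place $v$ the uniform measures on the conjugates of $P_m$ converge weakly to $\pi^*\mu/\deg\pi$.
\end{thm}

To obtain this form, extend $\pi$ to a finite map from a projective variety to $(\PP^1)^N$, and pull back the product of the canonically metrized line bundles. The resulting bundle is ample and semipositive, and the variety has height zero with respect to it.

\subsection{Varieties with dense small points are cosets}

\begin{prop}\label{CosetProp}
An irreducible closed subvariety $X\subset\GG_a^n$ with dense small points is a coset of a connected algebraic subgroup.
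\end{prop}
\begin{proof}
We first treat a hypersurface $Y\subset\GG_a^{e+1}$ with dense small points whose equation involves all the variables $x_0,\dots,x_e$. We may assume $e\geq1$. The projection of $Y$ to any proper subset of the coordinates is dominant. Fix a place $v$ at which at least one of $f_0,\dots,f_e$ is bad.

We claim that all of them are bad at $v$. If not, renumber so that the good ones are $f_0,\dots,f_s$, where $s<e$. Take $U$ and $Z$ from Proposition~\ref{LocalProp}~{\bf (a)}, and a generic small sequence in $Y$. By Theorem~\ref{EquiThm} on $\AA^e$, the proportion of conjugates lying above $U$ is eventually bounded away from zero. By the same theorem on $\AA^{s+1}$, the proportion with $(x_0,\dots,x_s)\in Z$ tends to zero. This contradiction proves the claim.

Suppose that $Y$ is not a coset. Then $Y-Y$ is dense in $\GG_a^{e+1}$. For otherwise its closure, being irreducible of dimension $e$, would equal $Y-Q$ for every $Q\in Y$, and would therefore be a subgroup.

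Take $U$, $l$ and $Z$ from Proposition~\ref{LocalProp}~{\bf (b)}, and let $M$ exceed the number of polydiscs of level $l$ in $\Asf^{e+1}$. Choose a generic small sequence $(P_{m,1},\dots,P_{m,M})$ in $Y^M$, and consider the following conditions on $\sigma\in\Aut(\Kbar/K)$:
\begin{itemize}
\item[(i)] $\pi(\sigma P_{m,a})\in U$ for every $a$;
\item[(ii)] every $\sigma P_{m,a}$ lies in a polydisc of level $l$;
\item[(iii)] $\sigma P_{m,a}-\sigma P_{m,b}\notin Z$ whenever $a\neq b$.
\end{itemize}
Condition (i) defines an open subset of $\Asf^{eM}$ containing a level polydisc. By Theorem~\ref{EquiThm}, it holds for a proportion of $\sigma$ with positive lower limit. Condition (ii) holds for a proportion tending to $1$. So does (iii), because each sequence $P_{m,a}-P_{m,b}$ is generic and small in $\AA^{e+1}$, and $Z$ is compact of measure zero.

For large $m$ some $\sigma$ therefore satisfies all three conditions. By (ii) and the choice of $M$, two of the points $\sigma P_{m,a}$ lie in the same polydisc of level $l$. By (i) their difference lies in $Z$, contrary to (iii). Hence $Y$ is a coset.

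For general $X$, choose coordinates $(x_i)_{i\in I}$ forming a transcendence basis of its function field. For $j\notin I$, there is an irreducible polynomial relation on $X$ between $x_j$ and these coordinates. In the variables which occur in it, this relation defines a hypersurface of the kind just treated, and hence a coset. The relations for all $j\notin I$ together define a coset of an algebraic subgroup whose projection to $\GG_a^I$ has finite kernel. This coset contains $X$ and has the same dimension, so $X$ is one of its components.
\end{proof}

\subsection{Torsion points on cosets}

\begin{prop}\label{TorsionProp}
Let $X\subset\GG_a^n$ be a coset of a connected subgroup $H$, and suppose that $X$ has dense small points. Let $\pi$ be a coordinate projection such that $\pi:H\to\GG_a^I$ is finite and surjective. If $P\in X$ and $\pi(P)$ is torsion, then $P$ is torsion.
\end{prop}
\begin{proof}
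We may assume that $\dim X>0$ and that $P$ is rational over $K$. Let $\{P_m\}$ be a generic small sequence in $X$. Since $H=X-X$, there is also a generic small sequence $\{Q_m\}$ in $H$. Theorem~\ref{EquiThm} applies to both $\{Q_m\}$ and $\{P_m-P\}$, so at each place $v$ their conjugates have the same limit measure.

Put $G=\max_iG_{f_i,v}(x_i)$. As $\{Q_m\}$ is small, the limit measure is supported on $\{G=0\}$. Thus for every $\epsilon>0$ the inequality $G(\sigma P_m-P)<\epsilon$ holds for a proportion of $\sigma$ tending to $1$. The same is true of $G(\sigma P_m)<\epsilon$. Now $(\ref{Ultra})$ gives $G(P)<\epsilon$. Since $v$ and $\epsilon$ are arbitrary, $h(P)=0$.
\end{proof}

\section{A Division Algebra of Correspondences}\label{AlgebraSection}

\subsection{Correspondences preserving torsion}
For two of our polynomials $f_1$ and $f_2$, define
\begin{equation*}
D(f_1,f_2)=\{\beta\alpha^{-1}\in\Dcal\mid\beta(\alpha^{-1}(T_{f_1}))\subseteq T_{f_2}\}.
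\end{equation*}
The condition does not depend on how the fraction is written. Using common denominators, one sees that $D(f_1,f_2)$ is an additive group and that $D(f_2,f_3)D(f_1,f_2)\subseteq D(f_1,f_3)$.

If $\delta=\beta\alpha^{-1}$ is a nonzero element of $D(f_1,f_2)$, the image of $(\alpha,\beta)$ is a curve with infinitely many torsion points. Proposition~\ref{TorsionProp}, applied to its second projection, gives
\begin{equation}\label{SameTorsion}
\alpha^{-1}(T_{f_1})=\beta^{-1}(T_{f_2}),
\end{equation}
and so $\delta^{-1}\in D(f_2,f_1)$. In particular $D_f=D(f,f)$ is a skew field. It contains every additive polynomial commuting with $f$, and hence the field $\FF_p(f)$.

\begin{prop}\label{FiniteProp}
$D_f$ has finite dimension as a left vector space over $\FF_p(f)$.
\end{prop}
\begin{proof}
Let $q=\deg f$. Fix a bad place $v$, write $G=G_{f,v}$, and choose $l$ such that there is more than one disc of level $l$. Then $\Gamma=E_l/B(R_l)$ is a nonzero finite $\FF_p$-vector space.

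Let $\beta\alpha^{-1}$ be a nonzero element of $D_f$. Apply Theorem~\ref{EquiThm} to a sequence of distinct points of the set $(\ref{SameTorsion})$, once with $\pi=\alpha$ and once with $\pi=\beta$. This gives $\alpha^*\mu/\deg\alpha=\beta^*\mu/\deg\beta$. The difference between $G\circ\alpha/\deg\alpha$ and $G\circ\beta/\deg\beta$ is therefore a continuous function on the Berkovich projective line with zero Laplacian. It is constant and vanishes at $0$, so
\begin{equation}\label{GreenEq}
G\circ\beta=\frac{\deg\beta}{\deg\alpha}\,G\circ\alpha.
\end{equation}

Now let $\beta_1\alpha^{-1},\dots,\beta_u\alpha^{-1}\in D_f$ be linearly independent over $\FF_p(f)$. For $N\geq1$ the space
\begin{equation*}
V_N=\Big\{\sum_{i=1}^u g_i(f)\beta_i\ \Big|\ g_i\in\FF_p[X],\ \deg g_i<N\Big\}
\end{equation*}
has dimension $uN$ over $\FF_p$. There is an integer $c\geq0$, independent of $N$, such that all its elements have degree at most $q^{N+c}\deg\alpha$. Let $E'=\alpha^{-1}(E_{l+N+c})$. This group is a union of at most $q^{l+N+c}\deg\alpha$ cosets of a disc $B'$ about $0$.

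By $(\ref{Levels})$ and $(\ref{GreenEq})$, each $\beta\in V_N$ maps $E'$ into $E_l$. The disc $\beta(B')$ lies in $B(R_l)$, since finitely many discs of radius $R_l$ cannot cover a larger disc. We obtain a linear map
\begin{equation*}
V_N\longrightarrow\mathrm{Hom}_{\FF_p}(E'/B',\Gamma).
\end{equation*}
This map is injective. Indeed, by $(\ref{SameTorsion})$ a nonzero $\beta$ maps the subset $\alpha^{-1}(T_f)$ of $E'$ onto $T_f$, and $T_f\supseteq\ker(f^l)$ surjects onto $\Gamma$. Comparing dimensions,
\begin{equation*}
uN\leq\bigl((l+N+c)\log_pq+\log_p\deg\alpha\bigr)\dim\Gamma.
\end{equation*}
Letting $N\to\infty$ gives $u\leq(\log_pq)\dim\Gamma$.
\end{proof}

\subsection{The center}
We need two classical facts about a skew field $D$ with center $C$. First, if $D$ has finite dimension on one side over a commutative subfield, then it has finite dimension over $C$ (\cite{Lam}, (15.8)). Second, by a theorem of Wedderburn, the minimal polynomial over $C$ of an algebraic element $\delta$ is a product of factors $X-\delta_i$, with each $\delta_i$ conjugate to $\delta$ in $D$ (\cite{Lam}, (16.9)).

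Let $C_f$ be the center of $D_f$. By Proposition~\ref{FiniteProp} and the first fact, the field $C'=C_f(f)$ is finite over both $\FF_p(f)$ and $C_f$. So $C_f$ is a global function field, and the valuation $w$ defines a place $\infty$ of it. Let $O_f$ be the ring of elements of $C_f$ which are regular away from $\infty$.

\begin{lem}\label{OrderLem}
The subring $O_f\cap\Kbar\{\tau\}$ has finite index in $O_f$.
\end{lem}
\begin{proof}
Conjugate elements of $D_f$ have the same valuation. By Wedderburn's theorem, every $\delta\in C'$ with $w(\delta)\geq0$ is therefore integral over the valuation ring of $\infty$. It follows that $w$ is the only place of $C'$ above $\infty$. As $f$ has a pole at $w$, the ring $O_f$ lies in the integral closure $O'$ of $\FF_p[f]$ in $C'$.

The $\FF_p[f]$-module $O'$ is finitely generated and commutes with $f$. By Lemma~\ref{DenomLem}, $g(f)O'\subseteq\Kbar\{\tau\}$ for some nonzero $g\in\FF_p[X]$. The lemma follows since $O'/g(f)O'$ is finite.
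\end{proof}

\begin{prop}\label{CentralProp}
Given $f_1,\dots,f_n$, there are $\psi_1,\dots,\psi_n\in\Kbar\{\tau\}$ of a common degree greater than one such that $\psi_j\delta=\delta\psi_i$ for all $i,j$ and all $\delta\in D(f_i,f_j)$.
\end{prop}
\begin{proof}
The condition $D(f_i,f_j)\neq0$ is an equivalence relation on the indices. Conjugation by a nonzero $\delta\in D(f_i,f_j)$ is an isomorphism $D_{f_i}\to D_{f_j}$ preserving $w$. Two choices of $\delta$ differ by an inner automorphism, so the induced map on centers does not depend on $\delta$. Thus the rings $O_{f_i}$ belonging to one equivalence class are compatibly identified with a single ring $O$.

By Lemma~\ref{OrderLem}, the elements of $O$ which are additive polynomials under all these identifications form a subring of finite index. This subring contains a nonconstant element, which has a pole at $\infty$ and hence degree greater than one. We take its images as the $\psi_i$ for this class. All degrees are powers of $p$, so passing to suitable iterates makes them agree across the classes.
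\end{proof}

\section{Proofs of the Main Results}\label{ProofSection}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
It is clear that {\bf (b)} implies {\bf (a)}.

Assume {\bf (c)}, and write $X=\xi+H$ with $H$ stable under $\psi=\psi_1\times\dots\times\psi_n$. The torsion points are exactly the $\psi$-preperiodic points. Choose a finite surjective coordinate projection $\pi:H\to\GG_a^I$. If $\pi(P)$ is torsion, then the $\psi$-orbit of $P$ lies in finitely many fibers of $\pi$, so $P$ is torsion. Such points $P$ are dense in $H$, which proves {\bf (b)}.

Assume {\bf (a)}. Each $X(1/m)$ has a countable Zariski dense subset. These subsets, together with $X$, the modules and the base curve, descend to a countable algebraically closed field of constants, and this does not change heights. So we may suppose that $k$ is countable.

By Proposition~\ref{CosetProp}, $X$ is a coset of a connected subgroup $H$. Choose a finite surjective coordinate projection $\pi:H\to\GG_a^I$, and a point $\xi\in X$ with $\pi(\xi)=0$. By Proposition~\ref{TorsionProp}, $\xi$ is torsion. In particular $H=X-\xi$ has dense small points.

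Let $\psi_1,\dots,\psi_n$ be given by Proposition~\ref{CentralProp}. Each $\psi_i$ centralizes $D_{f_i}$, which contains the image of $\varphi_i$, so $\psi_i\in\End(\varphi_i)$. For $i\in I$ let $H_i$ be the identity component of the preimage in $H$ of the $i$-th axis of $\GG_a^I$. Then $\dim H_i=1$ and $H=\sum_{i\in I}H_i$.

Parametrize $H_i$ by $(\beta_1,\dots,\beta_n)$, where $\beta_i\neq0$. Proposition~\ref{TorsionProp} for $H$ shows that $\delta_j=\beta_j\beta_i^{-1}$ lies in $D(f_i,f_j)$ for every $j$. The group $\psi(H_i)$ is parametrized by $(\psi_1\beta_1,\dots,\psi_n\beta_n)$, and
\begin{equation*}
(\psi_j\beta_j)(\psi_i\beta_i)^{-1}=\psi_j\delta_j\psi_i^{-1}=\delta_j.
\end{equation*}
By $\S$~\ref{AdditiveSect} we get $\psi(H_i)=H_i$. Hence $\psi(H)=H$, which is {\bf (c)}.

Finally let $X$ be any closed subvariety. The Zariski closures of the sets $X(\epsilon)$ are equal to one closed set $X_0$ for all small $\epsilon$. Each component of $X_0$ satisfies {\bf (a)} and so is special, and by {\bf (b)} every special subvariety of $X$ lies in $X_0$. This proves the last assertion.
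\end{proof}

\begin{proof}[Proof of Theorem~\ref{MMThm}]
We may assume that $L$ is the algebraic closure of the function field of a projective variety $S$ over $\bar\FF_p$. Each monic polynomial $f_i$ has a coefficient $c_i$ which is transcendental over $\FF_p$, and we may take the $c_i$ to be rational functions on $S$. On a general linear curve section of $S$ they are all nonconstant. A general linear projection $S\dashrightarrow\PP^{\dim S-1}$ thus gives an algebraically closed subfield $k\subset L$, containing none of the $c_i$, over which $L$ has transcendence degree one. The monic form of $f_i$ is unique up to conjugation by a root of unity, so no $\varphi_i$ is isotrivial relative to $k$. Now Theorem~\ref{MainThm} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{PairCor}]
If {\bf (a)} holds, the diagonal is special by Theorem~\ref{MainThm}. It is then stable under some $\psi_1\times\psi_2$, which forces $\psi_1=\psi_2$ and gives {\bf (d)}. A common endomorphism $\psi$ as in {\bf (d)} satisfies $h_{\varphi_1}=h_\psi=h_{\varphi_2}$, which is {\bf (c)}. The torsion points are the points of height zero, so {\bf (c)} implies {\bf (b)} and {\bf (b)} implies {\bf (a)}.
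\end{proof}

\section{Examples}\label{ExampleSection}

\subsection{Isotrivial modules}
If $\varphi$ is defined over $\bar\FF_p$, then every element of $\bar\FF_p$ is torsion. Every subvariety of $\GG_a^n$ over $\bar\FF_p$, for instance the curve $xy=1$, then has dense torsion. Such a module has no bad place, so Proposition~\ref{LocalProp}~{\bf (b)} is not available.

\subsection{A special line which is not preperiodic}
Let $p$ be odd, let $K=\bar\FF_p(t)$, and put $\alpha=\tau^3+t\tau$. Define a Drinfeld $\FF_p[T]$-module by $\varphi_T=\alpha^2+\alpha$. It has special characteristic. It is non-isotrivial because $\varphi_T$ is monic and its coefficient of $\tau$ is $t$. Choose $\lambda\in\FF_{p^2}\setminus\FF_p$, and let $H$ be the line $y=\lambda x$.

We have $\alpha\lambda=\lambda^p\alpha$. So for nonzero $g\in\FF_p[X]$, the line $H$ is stable under $g(\alpha)\times g(\alpha)$ if and only if $g$ is even. In particular it is stable under $\alpha^2\in\End(\varphi)$, and therefore is special and has infinitely many torsion points.

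On the other hand $(X^2+X)^m$ is not even for any $m\geq1$, so $H$ is not periodic under $\varphi_T\times\varphi_T$. An isogeny acts injectively on the set of connected subgroups. Hence $H$ is not preperiodic either, and in particular it is not a submodule.

\end{document}
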